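# Fully dynamic planar nearest neighbors and 3D extreme points with logarithmic query time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully dynamic data structure with optimal $O(\log n)$ query time and polylogarithmic update time for planar nearest neighbor search and, more generally, for extreme point queries on a three-dimensional convex hull. For nearest neighbors, insertions take $O(\log^{1+\varepsilon}n)$ and deletions $O(\log^{2+\varepsilon}n)$ expected amortized time. This improves all three bounds of Chan's structure, which takes $O(\log^2 n)$ time for queries and insertions and $O(\log^4 n)$ for deletions.

## 1. Introduction

We maintain $n$ nonvertical planes in $\mathbb R^3$ under insertions and deletions. A query asks for the lowest plane over a point $q\in\mathbb R^2$. By duality, this is the extreme point problem for a dynamic 3D convex hull. By lifting, it includes planar nearest and farthest neighbor search.

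The table lists the best known bounds, with $O(\cdot)$ omitted. Update times are amortized. A dagger marks expected update times, and NN marks results for nearest neighbors only.

| | Query | Insertion | Deletion |
|---|---|---|---|
| Agarwal–Matoušek [1] | $\log n$ | $n^\varepsilon$ | $n^\varepsilon$ |
| Chan [4] † | $\log^2n$ | $\log^3n$ | $\log^6n$ |
| Kaplan et al. [14] | $\log^2n$ | $\log^3n$ | $\log^5n$ |
| Chan [5] | $\log^2n$ | $\log^2n$ | $\log^4n$ |
| de Berg–Staals [3] | $\log^2n/\log\log n$ | $\log^{3+\varepsilon}n$ | $\log^{5+\varepsilon}n$ |
| Iacono–Nekrich [13], NN | $\log n$ | $\log^{1+\varepsilon}n$ | not supported |
| **Theorem 1** | $\log n$ | $\log^{2+\varepsilon}n$ | $\log^{4+\varepsilon}n$ |
| **Theorem 2**, NN † | $\log n$ | $\log^{1+\varepsilon}n$ | $\log^{2+\varepsilon}n$ |

Iacono and Nekrich also handle deletions whose times are announced at insertion. Wang [17] claimed $O(\log^3n\log\log n)$ deletion time with slower queries, but the arXiv version reports an error that invalidates that result. To my knowledge, no fully dynamic structure combined $O(\log n)$ query time with polylogarithmic updates.

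**Theorem 1.** For every fixed $\varepsilon>0$ there is a deterministic structure that answers lowest-plane queries in $O(\log n)$ worst-case time. Insertions take $O(\log^{2+\varepsilon}n)$ and deletions $O(\log^{4+\varepsilon}n)$ amortized time.

**Theorem 2.** For every fixed $\varepsilon>0$ there is a Las Vegas structure that answers exact Euclidean nearest neighbor queries among planar sites in $O(\log n)$ worst-case time. On any fixed update sequence, insertions take $O(\log^{1+\varepsilon}n)$ and deletions $O(\log^{2+\varepsilon}n)$ expected amortized time.

The query time is optimal in the algebraic decision tree model, even for static sets.

We use the real RAM, with Boolean operations and shifts on $O(\log n)$-bit words. The input is in general position, so no four input planes share a point. In Theorem 2, sites and queries lie in an arbitrarily large triangle fixed in advance. Its size does not affect the bounds.

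**Ideas.** The logarithmic method [2] spreads the planes over many static structures, and previous fully dynamic polylogarithmic solutions search each of them separately. Fractional cascading [9] does not extend to general planar subdivisions [10]. Like Iacono and Nekrich, we avoid this barrier by skipping structures that cannot contain the answer.

Passing samples of the planes to smaller structures is fragile under deletions. We instead enclose groups of planes in simplices of dual space, as in Matoušek's shallow partitions [16], and pass on the vertices of these simplices. These *proxies* are lower bounds for their groups and remain so after deletions. Chan's deletion counters [4] ensure that few proxies lie below the answer, so proxies can be stored like ordinary planes.

Theorem 2 needs a second idea. Chan's structure keeps counters at logarithmically many scales. We replace them with certificates at a single scale, chosen by a greedy process that retires a site once it has appeared in too many certificates.

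## 2. Preliminaries

A *plane* is an affine function on a fixed triangle $\Omega$. This loses nothing in Theorem 1. On the quadrant $x,y\ge0$, dividing by $1+x+y$ turns each plane into an affine function of $(x,y)/(1+x+y)$, which ranges in a triangle. The other quadrants are symmetric.

By restarting whenever $n$ doubles or halves, we may assume that we start from the empty set and know a bound $N=\Theta(n)$ on its size. Each restart costs $O(n)$ insertions. We take $N$ larger than a suitable constant and put
$$L=\lceil\log_2N\rceil,\qquad \Lambda=L^8 .$$

The *depth* of a point $p=(q,z)$ in a collection of planes is the number of planes $h$ with $h(q)\le z$.

A *cell* consists of the points on or below a nonvertical triangle, called its *top*. The vertices of the top are its *corners*, and the projection of the top is its *base*. A plane *conflicts* with a cell if it passes strictly below a corner. A point of the cell is *inside* it if it is not on the top. Thus every plane on or below a point inside a cell conflicts with that cell. We also allow the trivial cell $\Omega\times\mathbb R$, which conflicts with every plane.

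We use two results on shallow cuttings.

**Fact A** [6, 16]. For $m$ planes and $t\ge1$, one can compute in $O(m\log m)$ time $O(1+m/t)$ cells whose bases tile $\Omega$, together with their conflict lists, each of size $O(t)$. Each cell contains every point over its base that has at most $t$ planes strictly below it.

**Fact B** [5, Lemma 4.1]. There are constants $\beta\ge2,c,c'$ with the following property. Suppose we have at most $m$ planes, $t\in[1,m]$, and at most $c'm/(\beta t)$ cells with conflict lists of size at most $c\beta t$. In $O(m+(m/t)\log m)$ time one can compute at most $c'm/t$ cells with conflict lists of size at most $ct$. They cover every point of the given cells that has at most $t$ planes strictly below it.

Fact B can be iterated from the trivial cell. Clipping the resulting cells to $\Omega$ changes only constants. Both facts extend to degenerate multisets of planes by perturbing and passing to the limit.

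If $p$ has depth at most $t$, then so do points slightly above $p$. Hence, in Fact A, $p$ is *inside* every cell whose base contains its projection. In Fact B, if $p$ is inside a given cell, then it is inside a new cell.

## 3. Layers

Fix an integer $b\in[2,L]$ and $k=L^{c_0}$, where $c_0\ge10$ is a constant. Let $A$ be a collection of $m$ planes, with $k^2\le m\le N^{O(1)}$. A *layer* on $A$ consists of:

- disjoint subsets of $A$, called *groups* (planes in no group are *leftovers*);
- a set of auxiliary planes for each group, called its *proxies*;
- a tiling of $\Omega$ by closed triangles, with each group *attached* to at most $\mu\le\Lambda$ triangles;
- a rule that *kills* groups as planes of $A$ are deleted (the other groups are *live*).

We require three properties.

**(L1)** There are at most $m/(4b)$ leftovers and at most $m\Lambda/k$ proxies. Each group has at most $k\Lambda$ members. The groups attached to any one triangle have at most $\Lambda$ proxies in total.

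**(L2)** Every member of a group is a convex combination of its proxies. In particular, over every point of $\Omega$, some proxy is on or below that member.

**(L3)** Let $p=(q,z)$ be *admissible*. Every live group with a proxy on or below $p$ is attached to every triangle containing $q$.

Each construction specifies its admissible points. By (L1) and (L3),
$$\text{at most $\Lambda$ proxies of live groups are on or below an admissible point.}\tag{1}$$

The *bucket* of a triangle is the union of its attached groups. It has $L^{O(1)}$ members. The *cost* of a layer is the time to build it and run its kill rule over all later deletions.

**Lemma 3.** One can deterministically build a layer with cost $O(mbL)$ and $\mu=O(bL)$, in which a point is admissible if at most $k/2$ undeleted planes of $A$ are on or below it. The groups killed by the first $d$ deletions have, in total, $O(bLd)$ members and at most $\Lambda d/k$ proxies.

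*Proof.* **The hierarchy.** This step follows [4, 5, 14]. Let $\lambda=C_1bL$ for a large constant $C_1$. Put $t_i=\beta^ik$, and let $I$ be least with $t_I\ge m$. Set $A_I=A$, and let $\Gamma_I$ consist of the trivial cell. For $i=I-1,\dots,0$:

1. Compute cells $\Gamma_i$ for $A_{i+1}$ with parameter $t_i$. Use Fact B on $\Gamma_{i+1}$ if $i\ge1$, and Fact A if $i=0$.
2. Let $A_i$ consist of the planes of $A_{i+1}$ that conflict with at most $\lambda$ cells of $\Gamma_i\cup\dots\cup\Gamma_I$.

This takes $O(mL)$ time. The conflict lists have $O(mL)$ entries, and each removed plane accounts for more than $\lambda$ of them. So $|A\setminus A_0|\le m/(8b)$.

**Groups and proxies.** Altogether the cells have $O(m/k)$ corners. Each plane of $A_0$ is strictly below at most $3\lambda$ of them.

Regard a plane as its coefficient vector in $\mathbb R^3$. Passing strictly below a given corner is then an open lower halfspace condition. Apply Fact A upside down, with $t=3\lambda$, to the planes bounding these halfspaces, over a triangle containing the projections of all points of $A_0$. This gives $O(m/(k\lambda))$ prisms that cover $A_0$, each meeting $O(\lambda)$ of the open halfspaces.

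Truncate the prisms to a bounded region containing $A_0$. In each prism, triangulate the arrangement of its $O(\lambda)$ bounding planes. We obtain $O(m\lambda^2/k)$ relatively open simplices, of dimensions zero to three. On each simplex, the set of open halfspaces containing a point is constant. At a vertex of the simplex, this set can only shrink.

Assign each plane of $A_0$ to a simplex containing it. To do so, find its prism by planar point location, find its arrangement face by its sign vector, and scan the $O(\lambda)$ simplices of that face. This takes $O(\lambda)$ time per plane. The preprocessing takes $O(\lambda^4)$ time per prism, which is $O(m)$ in total.

Let $r=\lfloor k/(C_2b\lambda^2)\rfloor\ge1$ for a large constant $C_2$. Split the planes assigned to each simplex into groups of exactly $r$, leaving fewer than $r$ over. This creates at most $m/(8b)$ further leftovers. The proxies of a group are the at most four vertices of its simplex. Thus (L2) holds, and:

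> $(*)$ All members of a group conflict with the same cells. A proxy conflicts only with cells that the members of its group conflict with.

The tiling consists of the bases of $\Gamma_0$. Attach each group to the bases of the cells of $\Gamma_0$ it conflicts with. Then $\mu\le\lambda$, and each triangle has $O(k/r)=O(L^5)$ attached groups. There are at most $4m/r$ proxies. This proves (L1).

**The kill rule.** For $i\ge1$, each cell of $\Gamma_i$ counts the deleted planes of $A_i$ that conflict with it. When the count reaches $t_{i-1}/2$, kill all groups conflicting with the cell. They have $O(t_i)$ members in total.

A deletion increments at most $\lambda$ counters. So $d$ deletions kill groups with $O(\lambda d)$ members and $O(\lambda d/r)=O(L^7d/k)$ proxies. The latter is at most $\Lambda d/k$.

**Property (L3).** Let $p=(q,z)$ be admissible, and let $w$ be a proxy of a live group with $w(q)\le z$. Put $p'=(q,w(q))$.

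Suppose $p'$ is inside a cell $\Delta\in\Gamma_i$ with $i\ge1$, as it is for $i=I$. Then $w$ conflicts with $\Delta$, and by $(*)$ so does its group. Since the group is live, the counter of $\Delta$ is below $t_{i-1}/2$. Every plane of $A_i$ on or below $p'$ conflicts with $\Delta$. Therefore the depth of $p'$ in $A_i$, counting deleted planes too, is at most
$$t_{i-1}/2+k/2\le t_{i-1}.$$
Hence $p'$ is inside a cell of $\Gamma_{i-1}$.

By induction we reach $i=1$, where Fact A shows that $p'$ is inside every cell of $\Gamma_0$ whose base contains $q$. By $(*)$, the group is attached to all these bases. ∎

## 4. Maintaining layers

We use two variants of the logarithmic method. In the *plain* variant, the *items* are the current input planes. In the *self-indexing* variant, the proxies of live groups are also items.

Put $m_i=k^3b^i$, and let $\ell$ be least with $m_\ell\ge N$. Then $\ell\le L$ and $\ell=O(L/\log b)$. Level 0 is a list called the *buffer*. Each of the levels $1,\dots,\ell$ is empty or holds a layer. Every item has one *home*, which is either the buffer or a live group.

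**Updates.** An inserted plane goes to the buffer. A deleted item is removed from its home and reported to every current layer built on a set containing it. When a group is killed, its undeleted members move to the buffer. In the self-indexing variant, its proxies are then deleted recursively. An *arrival* is an insertion or a move from a killed group.

**Rebuilding.** Let $n_i$ count the items with homes in levels $0,\dots,i$, excluding proxies created by those levels. Note that $n_\ell\le N$.

If $n_0>m_0$ at the end of an update, take the least $i$ with $n_i\le m_i$. Let $A$ be the $n_i$ items just counted. Empty the buffer and discard the layers in levels $1,\dots,i$, together with their proxies. Then, for $j=i,\dots,1$:

- If $|A|\le m_{j-1}/2$, leave level $j$ empty.
- Otherwise build a layer on $A$ in level $j$. Replace $A$ by its leftovers, adding its proxies in the self-indexing variant.

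Put the final set $A$ in the buffer.

Since $k\ge4b\Lambda$, property (L1) shows that building a layer shrinks $A$ by a factor of at least $2b$. So after this *rebuild of index $i$* we have $n_j\le m_j/2$ for all $j<i$. The procedure also maintains the following invariant:
$$\text{A proxy created by level $j$ occurs only in levels smaller than $j$.}\tag{2}$$

**Lemma 4.** Over a sequence with $a$ arrivals, the sets handled by all rebuilds have total size $O(b\ell a)$. Every layer is built on at least $k^3/2$ planes.

*Proof.* A rebuild of index $i$ handles sets of total size $O(m_i)$ and requires $n_{i-1}>m_{i-1}$. Initially, and after every rebuild of index at least $i$, we have $n_{i-1}\le m_{i-1}/2$. Smaller rebuilds do not change $n_{i-1}$. It increases only through arrivals, by at most one each. So there are at most $2a/m_{i-1}$ rebuilds of index $i$. Summing over $i$ gives the first claim. The second is immediate from the procedure. ∎

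## 5. Logarithmic query time

**Signposts.** Suppose we have $L^{O(1)}$ triangles, each labeled with a level. Form the arrangement of the lines supporting their edges. For each face, of any dimension, store:

- a bit mask of the labels for which some triangle contains the face;
- an array giving one such triangle for each of these labels.

Add a point location structure. We call the result a *signpost*. It takes $L^{O(1)}$ time to build and returns the mask and a pointer to the array in $O(\log L)$ time.

A query will consult many signposts, but it needs only one triangle per level. It keeps a mask of the levels already found and reads array entries only for new bits. Each new bit is extracted by binary search in $O(\log L)$ time. Thus consulting $x$ signposts takes $O((x+\ell)\log L)$ time.

**Proposition 5 (the index).** For a dynamic multiset $W$ of at most $N$ planes, one can deterministically maintain a family of subsets of $W$, each of size $L^{O(1)}$, with these guarantees:

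1. Given $q$, one can find in $O(L)$ time $O(L/\log L)$ subsets whose union contains every $w\in W$ for which $(q,w(q))$ has depth at most $L^9$ in $W$.
2. Updates take $L^{O(1)}$ amortized time, including the time to list all subsets that are created or changed.

*Proof.* Use the self-indexing variant with Lemma 3, $b=L$ and $k=L^{10}$. Then $\ell=O(L/\log L)$. Treat the buffer as the only bucket of level 0. The required subsets are the intersections of the buckets with $W$.

Give each bucket a signpost. It contains, for every proxy in the bucket, the triangles to which that proxy's group is attached. The buffer's signpost is rebuilt after every update. The other signposts are static. By (2), they refer only to larger levels, which cannot be discarded while they exist.

**Query.** Consult the buffer's signpost. Then, for $i=1,\dots,\ell$, if a level-$i$ triangle containing $q$ has been found, visit its bucket and consult its signpost. Return all visited buckets, including the buffer. This takes $O((\ell+1)\log L)=O(L)$ time.

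**Correctness.** Let $p=(q,z)$ have depth at most $L^9$ in $W$.

First, $p$ is admissible in every layer, by downward induction on the level. By (2), the undeleted planes of level $i$ are input planes or proxies of live groups in larger levels. By (1) and the induction hypothesis, at most
$$L^9+(\ell-i)\Lambda\le2L^9\le k/2$$
of them are on or below $p$.

Second, every item $h$ on or below $p$ belongs to a visited bucket in the level of its home. We prove this by upward induction. It is clear for the buffer. Suppose the home of $h$ is a group $Q$ in level $i$. By (L2), some proxy $w$ of $Q$ is on or below $p$. Its home is in a smaller level, so $w$ belongs to a bucket visited earlier.

By (L3), $Q$ is attached to every level-$i$ triangle containing $q$. The signpost of that earlier bucket therefore supplies such a triangle. Whichever such triangle the query has recorded, its bucket contains $h$.

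**Updates.** Suppose there are $d$ input deletions and $D$ item deletions in all. Each is reported to at most $\ell$ layers, so Lemma 3 gives
$$D\le d+\ell\Lambda D/k\le d+D/2 .$$
Thus $D\le2d$, and deletions cause $O(bL\ell d)$ arrivals. By Lemma 4, all layers and signposts cost $L^{O(1)}$ per update. A deleted plane lies in at most $\ell\mu+1$ buckets, so the changed subsets can be listed within the same bound. ∎

**Corollary 6.** Lowest-plane queries can be answered in $O(\log N)$ worst-case time with $\log^{O(1)}N$ deterministic amortized update time.

*Proof.* Store the lower envelope of each subset with a point location structure, and rebuild it when the subset changes. The answer point has depth at most three. So it suffices to search each returned subset, in $O(\log L)$ time each. ∎

## 6. Reducing the update time

We now apply the index only to proxies, which are rare.

Fix a small constant $\eta>0$. Run the *plain* variant of Section 4 with $b=\lceil L^\eta\rceil$, so that again $\ell=O(L/\log L)$. We may use any layers in which every point on the current lower envelope of the input is admissible. Add two kinds of structures:

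- Store the proxies of all live groups in one index from Proposition 5. There are at most $\ell N\Lambda/k\le N$ of them. Give each subset of the index a signpost for the triangles attached to its proxies' groups, and rebuild it when the subset changes.
- Store the undeleted planes of each bucket, and of the buffer, in a separate copy of Corollary 6. These sets have size $L^{O(1)}$. Their queries take $O(\log L)$ time and their updates $(\log L)^{O(1)}$ amortized time.

These structures are brought up to date at the end of each update.

**Query.** Query the index and consult the signposts of the returned subsets. Then search the buffer and the bucket of each triangle found, at most one per level. This takes $O(L)$ time.

To see that this is correct, let $h$ be a lowest plane over $q$, and let $p=(q,h(q))$. By (1), at most $\ell\Lambda\le L^9$ stored proxies are on or below $p$, so the returned subsets contain all of them. If the home of $h$ is a group, one of these proxies belongs to that group, by (L2). By (L3), we then find a triangle whose bucket contains $h$.

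**Update time.** Inserting and later deleting a proxy costs $L^{c_1}$ amortized time, including signposts. The constant $c_1$ does not depend on the value of $k$ in the plain variant, because the index has its own parameters and $\mu\le\Lambda$. Choose $k\ge\Lambda L^{c_1}$. The proxies of a layer on $m$ planes then cost $O(m)$ in total.

The buckets of the layer have at most $\mu m$ entries, each inserted once and deleted at most once. If layers cost $\tau$ per plane, Lemma 4 bounds the total update time for $a$ arrivals by
$$O\Big(a\cdot bL\big(\tau+\mu(\log L)^{O(1)}\big)\Big).\tag{3}$$

**Proof of Theorem 1.** Use Lemma 3. Points on the lower envelope have depth at most three, so they are admissible. We have $\tau,\mu=O(bL)$, so an arrival costs $L^{2+O(\eta)}$. An insertion is one arrival. A deletion causes $O(bL\ell)\le L^{2+O(\eta)}$ arrivals, amortized. Take $\eta$ sufficiently small in terms of $\varepsilon$. ∎

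## 7. Faster updates for nearest neighbors

Identify a site $x$ in the interior of $\Omega$ with the plane $q\mapsto|x|^2-2x\cdot q$. The lowest plane over $q$ is its nearest site. In particular, each site is the unique lowest plane over its own position. We assume general position also with respect to the three vertical walls over the boundary of $\Omega$.

For a nonempty set $X$ of sites, let
$$P(X)=\{(q,z):q\in\Omega,\ z\le g(q)\text{ for all }g\in X\}.$$
This is a simple polyhedron with $2|X|+1$ vertices. For any plane $w$, its *signature* $\sigma_X(w)$ is the set of vertices of $P(X)$ on or above $w$. Convexity gives the following properties.

- Every signature is connected in the edge graph of $P(X)$, which has maximum degree three.
- If $w$ is on or below a point in the convex hull of some vertices, then one of those vertices is in $\sigma_X(w)$.
- Every site has a nonempty signature. By general position, a site outside $X$ passes through no vertex.

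We use three more known results.

**Fact C** [12]. Halfspaces cut off $O(v\lambda^2)$ distinct subsets of size at most $\lambda$ from $v$ points in $\mathbb R^3$. For a random sample $R$ of $m$ sites, the expected total size of their signatures $\sigma_R$ is $O(m)$.

**Fact D** [4, 5]. Ray shooting from a point of $P(X)$ to the point where the ray leaves $P(X)$ can be supported in polylogarithmic time, with polylogarithmic amortized time per update of $X$.

**Fact E** [7, 8, 11]. Two Delaunay triangulations can be merged in linear time. From a Delaunay triangulation one can compute that of any subset in linear expected time, and a Euclidean minimum spanning tree in linear time.

**Lemma 7.** Let $b=\lceil L^\eta\rceil$ with $\eta$ small, and let $k$ be a sufficiently large power of $L$. Given the Delaunay triangulation of $A$, one can build a layer with expected cost $mb^{O(1)}$ and $\mu=b^{O(1)}$, in which a point is admissible if no undeleted site of $A$ is strictly below it.

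For any deletion order fixed in advance, there is a random variable $Y\ge0$ with $\mathbb E Y\le2$ such that, for all $d$, the groups killed by the first $d$ deletions have at most $b^{O(1)}(d+kY)$ members. All exponents of $b$ are absolute constants.

Sections 7.1–7.4 prove the lemma.

### 7.1 A sample that tolerates removals

Put
$$s=m/k,\qquad \delta=b^{-2},\qquad \gamma=\delta^2,\qquad \lambda=\lceil10/\gamma\rceil .$$
Form $R$ by choosing each site of $A$ independently with probability $1/k$. Abort the attempt unless $s/2\le|R|\le2s$.

Call $X\subseteq R$ *large* if $|R\setminus X|\le\gamma s$. Call a site $h\in A\setminus R$ *heavy for $X$* if $|\sigma_X(h)|>\lambda$.

**Lemma 8.** With probability $1-o(1)$, the attempt is not aborted and every large $X$ satisfies:

(a) For every set $U$ of at most $\gamma s$ vertices of $P(X)$, at most $\delta m$ sites pass strictly below some vertex of $U$.

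(b) At most $2\delta m$ sites are heavy for $X$.

*Proof.* The size condition follows from Chernoff's bound.

For (a) we use a sample compression argument [15]. Suppose $U$ violates (a), and let $B\subseteq X$ be the at most $3\gamma s$ sites defining its vertices. Then $U$ is a set of vertices of $P(B)$. The set $S(U)$ of sites strictly below some vertex of $U$ has more than $\delta m$ elements. It is disjoint from $X$, so $|S(U)\cap R|\le\gamma s\le\delta s/2$.

Now fix any $B\subseteq A$ with $|B|\le3\gamma s$, and any set $U$ of vertices of $P(B)$ with $|S(U)|>\delta m$. Since $S(U)$ is disjoint from $B$, Chernoff's bound gives
$$\Pr\big[B\subseteq R\text{ and }|S(U)\cap R|\le\delta s/2\big]\le k^{-|B|}e^{-\delta s/8}.$$
Summing over $B$ and $U$ bounds the failure probability by
$$\sum_{j\le3\gamma s}\frac{s^j}{j!}\,2^{2j+1}e^{-\delta s/8}
\le\exp\big(O(\gamma s\log(1/\gamma))-\delta s/8\big)=o(1).$$

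For (b), draw $\lfloor\gamma s\rfloor$ random vertices from the at most $5s$ vertices of $P(X)$. Each heavy signature is hit with probability at least $1/2$. Some outcome therefore hits the signatures of at least half of the heavy sites, and (a) applies. ∎

Below, Lemma 8 is used only to bound the number of discarded sites. Discarded sites and the sites of $R$ become the leftovers.

### 7.2 Construction

**Step 1: classes.** Discard the sites heavy for $R$. Partition the remaining sites of $A\setminus R$ into *classes* by their signature $\sigma_R$. By Fact C, there are at most $M=O(s\lambda^2)$ classes.

Discard the classes with more than $k/\gamma$ sites. There are at most $\gamma s$ such classes. Choosing one signature vertex from each and applying Lemma 8(a) shows that they contain at most $\delta m$ sites.

**Step 2: guards.** Set
$$J=\lceil\lambda^2/(\gamma\delta)\rceil,\qquad T=\lceil3\lambda JM/(\gamma s)\rceil .$$
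Both are $b^{O(1)}$. Start with $X=R$. While more than $\delta\gamma s$ classes are unprocessed, choose an unprocessed class $C$ uniformly at random and do the following.

1. Draw $J$ members of $C$ independently and uniformly. Record those of their signatures $\sigma_X$ that have size at most $\lambda$.
2. For each recorded signature, form a *subclass* from the members of $C$ with that signature. Discard the other members.
3. Declare the sites defining the vertices of the recorded signatures to be the *guards* of $C$. There are at most $3\lambda J$ of them.
4. Remove from $X$ every site that now guards $T$ classes.

At most $3\lambda JM/T\le\gamma s$ sites are removed, so $X$ is always large. At the end, discard the unprocessed classes. They contain at most $\delta m$ sites.

To bound the other losses, condition on the history before an iteration in which $j$ classes are unprocessed. We sum, over these classes, the expected loss if that class were chosen. Heavy sites contribute at most $2\delta m$. A signature of size at most $\lambda$ shared by a fraction $x$ of a class $C$ contributes
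$$|C|\,x(1-x)^J\le k/(\gamma J).$$
There are $O(s\lambda^2)$ such pairs of a class and a signature, by Fact C applied to the vertices of $P(R)$ and $P(X)$ together.

The sum is therefore $O(\delta m)$, and the iteration loses $O(\delta m/j)$ sites in expectation. Summing over $\delta\gamma s<j\le M$ gives an expected loss of $O(\delta m\log(1/\delta))$.

**Step 3: groups.** Let $X^*$ be the final $X$. Discard the sites heavy for $X^*$, and split each subclass into *groups* by the signature $\sigma_{X^*}$.

As before, there are $O(s\lambda^2)$ pairs of a class and a final signature. Each class has at most $J$ subclasses, so there are $O(Js\lambda^2)$ groups. Hence, for some $\kappa=O(J\lambda^3/\gamma)$, at most $\gamma s$ vertices of $P(X^*)$ belong to the final signatures of more than $\kappa$ groups. Discard every group whose final signature contains such a vertex. By Lemma 8(a), this loses at most $\delta m$ sites.

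Given the event in Lemma 8, the expected number of leftovers is
$$O\big(m/k+\delta m\log(1/\delta)\big)=o(m/b).$$
Abort if there are more than $m/(4b)$ leftovers. By Markov's inequality, an attempt succeeds with probability at least $1/2$. Repeat until one succeeds.

**Step 4: triangles.** Triangulate each top facet of $P(X^*)$ in zigzag fashion, so that each vertex lies in at most three triangles of that facet. The projections tile $\Omega$. Attach a group to every triangle that has a vertex in its final signature. Then $\mu\le9\lambda$, and each triangle has at most $3\kappa$ attached groups.

**Step 5: proxies.** Consider a group $Q$. Let $X$ be the set used when its class was processed. Let $\sigma$ and $\sigma^*$ be the common signatures of its members in $P(X)$ and $P(X^*)$.

Let $Z\subset\Omega$ consist of the three vertices of $\Omega$ and the projections of the vertices in $\sigma$ and $\sigma^*$ and of their neighbors in the respective edge graphs. Define
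$$\Pi_Q=\Big\{w:\ \min_{h\in Q}h(q)\le w(q)\le\max_{h\in Q}h(q)\ \text{ for all }q\in Z\Big\}.$$
This is a bounded polytope in the three-dimensional space of planes. It contains $Q$ and has $O(\lambda)$ vertices. These vertices are the proxies of $Q$.

Every $w\in\Pi_Q$ passes strictly below the vertices of $\sigma$ and strictly above their neighbors outside $\sigma$. The same holds for $\sigma^*$. Since signatures are connected,
$$\sigma_X(w)=\sigma,\qquad \sigma_{X^*}(w)=\sigma^* .\tag{4}$$

Property (L2) is immediate. Property (L1) holds because all the factors $b^{O(1)}$ above are at most $\Lambda$ when $\eta$ is small.

### 7.3 Deletions

The kill rule is: when a guard of a class is deleted, kill all groups of that class.

**Property (L3).** Let $p=(q,z)$ be admissible, and let $w$ be a proxy of a live group $Q$ with $w(q)\le z$. Use the notation of Step 5. We claim that $p\in P(X)$.

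Suppose not. Follow the segment from a vertex of $\sigma$ to $p$, and let $p'\ne p$ be its last point in $P(X)$. Then $p'$ is strictly above $w$. Since the segment stays over $\Omega$, some site $g\in X$ passes through $p'$ and strictly below $p$.

The facet of $g$ contains $p'$, so it has a vertex above $w$. By (4), this vertex is in $\sigma$, and thus $g$ is a guard of the class of $Q$. As $Q$ is live, $g$ is undeleted. This contradicts the admissibility of $p$.

Hence $p\in P(X)\subseteq P(X^*)$. Every top triangle of $P(X^*)$ over $q$ therefore has a vertex on or above $w$. By (4), that vertex is in $\sigma^*$, so $Q$ is attached to the triangle.

**Members of killed groups.** Only deletions from $R$ kill groups, and each kills groups with at most $Tk/\gamma$ members in total. Let $H_d$ count the sites of $R$ among the first $d$ sites in the deletion order, and put
$$Y=\max_{d\ge0}\,(H_d-2d/k).$$
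For a single attempt, $\exp(H_d-2d/k)$ is a supermartingale, because $1+(e-1)/k\le e^{2/k}$. The maximal inequality gives $\Pr[Y\ge y]\le e^{-y}$, so $\mathbb EY\le1$. Conditioning on success at most doubles this expectation.

The first $d$ deletions thus kill groups with at most $(T/\gamma)(2d+kY)$ members, as claimed.

### 7.4 Construction time

**Step 1.** Computing $P(R)$ takes $O(sL)=O(m)$ time. To find all signatures, traverse a Euclidean minimum spanning tree of $A$, obtained by Fact E. It has maximum degree at most six.

For a tree edge $hh'$, the signatures $\sigma_R(h)$ and $\sigma_R(h')$ intersect or are adjacent. Indeed, both sites are nearest to the midpoint of the edge. All planes $h_t=(1-t)h+th'$, for $t\in[0,1]$, therefore pass through a common point of $P(R)$. Each $\sigma_R(h_t)$ is nonempty, connected, and contained in $\sigma_R(h)\cup\sigma_R(h')$. If those two sets were disjoint and nonadjacent, the values of $t$ for which $\sigma_R(h_t)$ meets one or the other would partition $[0,1]$ into two nonempty closed sets.

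We can thus find a vertex of $\sigma_R(h')$ by scanning $\sigma_R(h)$ and its neighbors, and find the rest by graph search. By Fact C, the total expected time is $O(m)$. Radix sorting the signatures of size at most $\lambda$ forms the classes in $mb^{O(1)}$ time.

**Step 2.** Maintain $P(X)$ using Fact D. For a class $C$, take a vertex $u$ of its signature in $P(R)$. Since $u\in P(X)$, a constant number of ray shots finds at most three vertices of $P(X)$ whose convex hull has a point on or above $u$:

1. Shoot upward from $u$ to a point $u'$ of a top facet.
2. Find a vertex of that facet with two more shots.
3. Shoot from that vertex through $u'$ to an edge, and find the endpoints of the edge. Skip this if the vertex is $u'$.

Every member of $C$ has one of these vertices in its signature. A graph search, stopped after $\lambda+1$ signature vertices, therefore handles each drawn member with $O(\lambda)$ ray shots. All uses of Fact D cost $s\,b^{O(1)}L^{O(1)}$, which is $O(m)$ for large enough $k$.

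To test whether another member has a recorded signature, compare it with the vertices of that signature and their neighbors. This costs $O(J\lambda)$ per site.

**Steps 3–5.** Compute $P(X^*)$ explicitly and find three starting vertices per class as above. Truncated graph searches give the final signatures in $O(\lambda)$ time per site. Grouping, attaching and computing the polytopes $\Pi_Q$ take $mb^{O(1)}$ time.

The expected number of attempts is at most two. This proves Lemma 7. ∎

### 7.5 Proof of Theorem 2

Use Section 6 with the layers of Lemma 7. Points on the current lower envelope are admissible. So queries are always correct and take $O(L)$ time.

Each layer keeps the Delaunay triangulation of the set on which it was built. In a rebuild of index $i$, use Fact E to extract from each discarded layer the triangulation of the sites whose homes are there. Merge these in increasing order of level, and finally merge in the triangulation of the buffer. Triangulations of the successive leftover sets are again obtained by Fact E. All this takes $O(m_i)$ expected time.

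The buffer itself is triangulated from scratch. At least half of its sites arrived since the previous rebuild, so this costs $O(L)$ per arrival. By (3), the expected total update time is at most
$$b^{O(1)}L\cdot\mathbb E a .$$

It remains to bound $\mathbb Ea$, which is finite because an update causes at most $N$ arrivals. Suppose the sequence has $u$ insertions and $d$ deletions. When a layer is built, the order in which its sites will be deleted is already fixed, and the layer uses fresh randomness. The bound in Lemma 7 holds for all prefixes of that order simultaneously. It therefore applies even though the lifetime of the layer is random.

Each deletion is reported to at most $\ell$ layers. By Lemma 4, at most $O(b\ell a/k^3)$ layers are built. Hence
$$\mathbb Ea\le u+b^{O(1)}\ell d+\frac{b^{O(1)}\ell}{k^2}\,\mathbb Ea .$$
The last coefficient is below $1/2$, so $\mathbb Ea\le2u+b^{O(1)}Ld$. The expected total update time is therefore
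$$b^{O(1)}\big(Lu+L^2d\big).$$
Taking $\eta$ sufficiently small in terms of $\varepsilon$ proves the theorem. ∎

## 8. What remains open

We do not obtain $O(\log n)$ update time. The faster deletion bound uses the fact that every lifted site appears on the lower envelope. For arbitrary planes, Theorem 1 pays a factor $\log^\varepsilon n$ over Chan's update times in exchange for optimal queries. Extending Lemma 7 to arbitrary planes is the natural next problem. We have not optimized the space, which is $n\log^{O(1)}n$, and we make no claim about the bit complexity of the proxies.
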